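# Smoothness of the density of states for the Anderson–Bernoulli model on a strip at small disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every strip of width at least two, and for every $k$, the integrated density of states of the Anderson–Bernoulli model is $C^k$ on the whole real line once the disorder is small enough. No arithmetic condition is imposed on the disorder. We also prove a restricted spectral gap for the transfer matrices, of a size independent of the energy and the disorder.

## §0. Summary

Consider $H=\Delta+\lambda V$ on the strip $\mathbb Z\times\{1,\dots,W\}$, $W\ge2$, where $\Delta$ is the adjacency operator and the $V_{n,i}$ are independent uniform signs. Our main result (Theorem 3) is the following.

> For every $k$ there is $\lambda_0(k,W)>0$ such that the integrated density of states (IDS) $\mathcal N(E)$ is $C^k$ on $\mathbb R$ whenever $0<|\lambda|<\lambda_0$.

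No coupling and no energy is excluded. In particular, the statement covers the spectral edges and the interior thresholds, where the free IDS is not even Lipschitz. On the way we obtain a uniform restricted spectral gap (Theorem 1) and, near the centre of the band, a $C^k$ density for the Furstenberg measure (Theorem 2).

For the chain $W=1$, Hölder continuity of the IDS is proved in [C-K-M] and [S-V-W]. Bourgain [B1] showed that the exponent tends to 1 as $\lambda\to0$, away from $E=0,\pm2$, and [H-V] gives a rate. The IDS is expected to become arbitrarily smooth at small disorder, and [B1, (5.6)] points to a restricted spectral gap as the way to prove this. That programme was carried out in [B2], inside the band, for a countable set of algebraic couplings with restrictions on their degree, height and conjugates. Arithmetic enters because the gap theorem used there, like that of [B-G], needs a Diophantine property. It is conjectured in [B2] that the gap holds without such hypotheses. On strips, smoothness is known when the single-site law has some regularity [K-S], [G], and Hölder continuity is known in the Bernoulli case [K-L-S].

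We prove the analogues of the conjectured gap and smoothness for every width $W\ge 2$. The original case $W=1$ is not settled here (see §6).

Two mechanisms replace arithmetic. First, sign changes at four suitable sites satisfy exact commutation relations. These allow an argument of property (T) type (§1), which handles the energies where all channels are open. Second, at the other energies a closed channel couples distant sites at every exponential scale, and a Dolgopyat-type inequality (§2) applies. Both give a gain that is independent of $\lambda$, while the losses tend to zero with $\lambda$.

## §1. Groups generated by four transvections

The first lemma is modelled on Shalom's proof of relative property (T) for $EL_2(\mathbb Z[\sigma])\ltimes\mathbb Z[\sigma]^2$ [Sh], which goes back to Burger. We only have shears divisible by $\sigma$, a setting in which property (T) itself fails (cf. [O]). In Lemma 1, $\|x\|$ is the distance from $x$ to $\mathbb Z$.

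**Lemma 1.** *For every $\eta>0$ there are $q\in\mathbb Z_+$ and $\varepsilon>0$ with the following property. Let $0<\sigma<1$ and*
$$\mathcal P=\{n_1\sigma+\dots+n_q\sigma^q:\ n_l\in\{1,\dots,2^{q+2}\}\}.$$
*Let $m$ be a probability measure on $\mathbb R^2$. Assume that $|m(g^{-1}S)-m(S)|\le\varepsilon$ for all Borel sets $S$, whenever $g$ is one of the shears*
$$(x,y)\mapsto(x+Py,y),\qquad (x,y)\mapsto(x,y+Px),\qquad P\in\mathcal P .$$
*Assume also that*
$$\int\big(\|\sigma^jx\|^2+\|\sigma^jy\|^2\big)\,dm\le\varepsilon\qquad(0\le j<q).\tag{1.1}$$
*Then $m([-R,R]^2)>1-\eta$, where $R$ depends only on $\sigma$.*

*Proof.* Put $M=2^{q+2}$, $\alpha=1/(2M(1+qM))$ and
$$J(x)=\min\{j\ge0:\ \|\sigma^jx\|\ge\alpha2^{-j}\}\in\{0,1,\dots,\infty\}.$$
If $J(x)=\infty$, then $|x|\le R:=\sigma^{-\log_2(1/\sigma)}$. Indeed, if $|x|>1/2$, the least $j$ with $|\sigma^jx|\le1/2$ satisfies $\sigma/2<\|\sigma^jx\|<2^{-j-1}$.

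Choose the $n_l$ independently and uniformly. We claim that for every $x$,
$$\mathbb P\,[J(x+Py)\ge J(y)]\le2^{-q}\qquad\text{if } q\le J(y)<\infty.\tag{1.2}$$
Write $J=J(y)$, $y_j=\sigma^jy$ and $d=\|y_J\|$. The event in (1.2) implies
$$\Big\|\sigma^{J-i}x+\sum_{l=1}^q n_l\,y_{J-i+l}\Big\|<\alpha2^{i-J}\qquad(1\le i\le q).\tag{1.3}$$

Suppose $d\le1/M$. Take $i=1$ and fix $n_2,\dots,n_q$. The $M$ points $n_1y_J$ are $d$-separated mod 1, and (1.3) confines them to an open arc of length at most $4d$. So the probability is at most $4/M=2^{-q}$.

Suppose $d>1/M$. The terms with $l<i$ contribute at most $qM\alpha$. Hence (1.3) implies
$$\Big\|\sigma^{J-i}x+n_iy_J+\sum_{l>i}n_l\,y_{J-i+l}\Big\|<\frac1{2M}.$$
Given $n_{i+1},\dots,n_q$, this cannot hold for two consecutive values of $n_i$. Taking $i=q,\dots,1$ in turn proves (1.2).

Let $S_1=\{q\le J(y)<\infty,\ J(x)\ge J(y)\}$. Averaging the almost invariance of $m$ over $P$ and using (1.2) gives $m(S_1)\le\varepsilon+2^{-q}$. The same holds with $x$ and $y$ exchanged. By (1.1), the set where $\min(J(x),J(y))<q$ has measure at most $C_q\varepsilon$. Outside these three sets, $J(x)=J(y)=\infty$. Choose $q$ large and then $\varepsilon$ small. ∎

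Let $\langle\,,\rangle$ be a symplectic form on $\mathbb R^{2W}$ and $G=Sp(2W,\mathbb R)$. For vectors $u,v$, define $uv\in\mathfrak{sp}(2W)$ and the transvections $\tau_v(s)$ by
$$(uv)z=\langle u,z\rangle v+\langle v,z\rangle u,\qquad \tau_v(s)z=\exp(sv^2/2)z=z+s\langle v,z\rangle v .$$
Then $g(uv)g^{-1}=(gu)(gv)$ for $g\in G$. If $v,w$ are orthogonal to $u$, then $[uv,uw]=\langle v,w\rangle u^2$, and so
$$e^{uv}e^{uw}=e^{u(v+w)}\tau_u(\langle v,w\rangle),\qquad e^{uv}e^{uw}e^{-uv}e^{-uw}=\tau_u(2\langle v,w\rangle).\tag{1.4}$$

Call $v_1,\dots,v_4$ a *chain* if $\langle v_i,v_{i+1}\rangle=1$ and $\langle v_i,v_j\rangle=0$ for $|i-j|\ge2$. Fix a chain and a real number $t$, and put
$$\tau_i=\tau_{v_i}(t),\qquad \rho=v_1+v_3 .$$
The vector $\rho$ is orthogonal to $v_1,v_2,v_3$, and $\langle\rho,v_4\rangle=1$.

**Lemma 2.** *For $j\ge0$, each of*
$$e^{2t^{2j+3}\rho v_1},\quad e^{2t^{2j+2}\rho v_2},\quad \tau_{v_1}(8t^{2j+7}),\quad \tau_{v_2}(8t^{2j+5})$$
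*is a product of the $\tau_i^{\pm1}$ whose length does not depend on $t$.*

*Proof.* Treat $t$ as an indeterminate and let $\Gamma$ be the group generated by the $\tau_i$. Let $\Omega$ be the set of $v$ in the span of $v_1,v_2$ such that $e^{\rho v}\tau_\rho(s)\in\Gamma$ for some $s$. By (1.4), $\Omega$ is an additive group. It is invariant under $\tau_1$ and $\tau_2$, which fix $\rho$. It contains $tv_1$, because
$$\tau_3\tau_1^{-1}=e^{-t\rho v_1}\tau_\rho(t).$$
Since $\tau_2v_1-v_1=-tv_2$ and $\tau_1v_2-v_2=tv_1$, it contains all $t^{2j+1}v_1$ and $t^{2j+2}v_2$.

For $v\in\Omega$ and $i=1,2$, taking a commutator with $\tau_i$ shows that
$$e^{\rho(\tau_iv-v)}\,\tau_\rho(-\langle\tau_iv,v\rangle)\in\Gamma .$$
Dividing by the corresponding element for $-v$ gives $e^{2\rho(\tau_iv-v)}\in\Gamma$. This yields the first two families.

Now let $u$ be $v_1$ or $v_2$, and suppose $e^{a\rho u},e^{b\rho u}\in\Gamma$. Conjugating the second element by $\tau_4$ gives $e^{b(\rho-tv_4)u}$. By (1.4), its commutator with the first is $\tau_u(\pm2abt)$. This yields the other two families. ∎

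For a vector $f$ in a unitary representation $\pi$, put $d_f(g)=\|\pi(g)f-f\|$. Then $d_f(gg')\le d_f(g)+d_f(g')$ and $d_f(g^{-1})=d_f(g)$.

**Lemma 3.** *Let $0<|t|\le1/2$. For every unit vector $f$ in a unitary representation of $G$,*
$$d_f(\tau_\rho(s))\le C\max_id_f(\tau_i)+C(t)|s|\qquad(s\in\mathbb R),$$
*where $C$ is an absolute constant.*

*Proof.* Let $\mathcal J$ be the group generated by all $\tau_{v_1}(s)$, $\tau_{v_2}(s)$ and $e^{\rho v}$, with $v\in\operatorname{span}(v_1,v_2)$. The subgroup $Z=\{\tau_\rho(s)\}$ is central in $\mathcal J$, and $\mathcal J/Z\simeq SL_2(\mathbb R)\ltimes\mathbb R^2$.

Put $\sigma=8t^6$, $a=2t^3v_1$, $b=2t^2v_2$, and take $q,\varepsilon$ from Lemma 1 with $\eta=10^{-3}$. Let $F\subset\mathcal J$ consist of
$$\tau_{v_1}(tP),\ \ \tau_{v_2}(-P/t)\quad(P\in\mathcal P),\qquad e^{\sigma^j\rho a},\ \ e^{\sigma^j\rho b}\quad(0\le j<q).$$
The first two act on the plane by $(a,b)\mapsto(a,b+Pa)$ and $(a,b)\mapsto(a+Pb,b)$. By Lemma 2, the elements of $F$ are products of boundedly many $\tau_i^{\pm1}$.

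Consider first a representation $\pi$ of $\mathcal J$ in which $\tau_\rho(s)$ acts as the scalar $e^{irs}$. Let $f$ be a unit vector with $d_f\le\varepsilon/4$ on $F$. The representation $\pi\otimes\bar\pi$ factors through $\mathcal J/Z$. The spectral measure of $f\otimes\bar f$ for the translations, in coordinates dual to $a,b$, satisfies the hypotheses of Lemma 1. Its Fourier transform is $|\langle\pi(e^{\rho v})f,f\rangle|^2$.

This quantity is therefore at least $1-3\eta$ for $v$ in a neighbourhood of $0$ depending only on $t$. For such $v$, the vector $\pi(e^{\rho v})f$ is within $1/10$ of a unimodular multiple of $f$. Taking commutators as in (1.4), we get $|e^{irs}-1|\le2/5$ on an interval around $0$ depending only on $t$. Hence $|r|\le C(t)$.

In general, disintegrate over the characters of $Z$ and write $f=\int^\oplus f_r\,d\mu(r)$, with $\|f_r\|=1$ and $\mu$ a probability measure. Since $d_f(g)^2=\int d_{f_r}(g)^2d\mu$, Chebyshev's inequality gives
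$$\mu(|r|>C(t))\le16\varepsilon^{-2}\sum_{g\in F}d_f(g)^2\le C\max_id_f(\tau_i)^2 .$$
The lemma follows from $d_f(\tau_\rho(s))^2=\int|e^{irs}-1|^2d\mu$. ∎

## §2. A bilinear inequality on the Boolean cube

The argument in this section is Dolgopyat's [D], in the form of an induction on scales used by Dyatlov and Jin [D-J]. We need a version in which the scales in one variable depend on the other variable.

Let $X,Y$ be independent uniform strings of $\ell_1$ and $\ell_2$ letters from $\{1,-1\}^W$. A *cylinder* is a set of strings obtained by prescribing some initial letters. For a real function $\Phi(X,Y)$, put
$$\square\Phi=\Phi(X_1,Y_1)-\Phi(X_2,Y_1)-\Phi(X_1,Y_2)+\Phi(X_2,Y_2).$$
Assume that there are constants $\theta<1$, $C_1$, $r$ and a positive function $s(I,J)$ of pairs of cylinders with the following properties.

1. Prescribing one more letter in $I$ or in $J$ multiplies $s$ by a factor in $[1/C_1,\theta]$.
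2. $|\square\Phi|\le s(I,J)$ for $X_i\in I$, $Y_i\in J$.
3. If $I$ and $J$ have at least $r$ free letters, there are cylinders $I_1,I_2\subset I$ and $J_1,J_2\subset J$, each with $r$ more letters prescribed, such that $|\square\Phi|\ge s(I,J)/C_1$ for $X_i\in I_i$, $Y_i\in J_i$.

Let $s_0$ be the value of $s$ when no letter is prescribed.

**Lemma 4.** *There are $c,C>0$, depending only on $\theta,C_1,r,W$, such that if $s_0\ge1$ and $\ell_1,\ell_2\ge C(1+\log s_0)$, then for every function $a$,*
$$\mathbb E_Y\big|\mathbb E_X\,a(X)e^{i\Phi(X,Y)}\big|^2\le Cs_0^{-c}\,\mathbb E|a|^2 .\tag{2.1}$$

*Proof.* We use small constants $\varepsilon_1,\varepsilon_2,\varepsilon_3$, chosen in this order, with $\varepsilon_2\le\min(\varepsilon_1/4,C_1^{-r-1})$. Fix $r'\ge r$ with $\theta^{r'}\le\varepsilon_2$.

Pick a point $X_I$ in each cylinder $I$ and put
$$F_I(Y)=\mathbb E\big[a(X)e^{i(\Phi(X,Y)-\Phi(X_I,Y))}\,\big|\,X\in I\big].$$
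Let $\|F\|_J$ be the least $A$ such that $|F|\le A$ on $J$ and $\operatorname{osc}_{J''}F\le\varepsilon_1\theta^dA$ on each cylinder $J''\subset J$ with $d\ge0$ more letters prescribed. Let $\mathcal I_\beta(J)$ be the partition into maximal cylinders $I$ with $s(I,J)\le\beta$. Define
$$Q(J)=\sum_{I\in\mathcal I_{\varepsilon_2}(J)}\mathbb P(I)\,\|F_I\|_J^2 .$$
By properties 1 and 2, $Q(J)\le\mathbb E|a|^2$ when $J$ is the whole space. By Cauchy–Schwarz, the square in (2.1) is at most $Q(J)$ for $Y\in J$.

Let $J'$ run over the cylinders in $J$ with $r'$ more letters prescribed. We show that
$$\mathbb E_{J'}Q(J')\le(1-\varepsilon_32^{-Wr'})\,Q(J)\tag{2.2}$$
whenever $\mathcal I_1(J)$ is not the trivial partition. By property 1 this can be iterated about $c\log s_0$ times, which gives (2.1).

The partition $\mathcal I_{\varepsilon_2}(J)$ refines $\mathcal I_1(J)$, which refines $\mathcal I_{\varepsilon_2}(J')$. Denote their members by $I$, $I^*$, $I^+$ respectively, and put
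$$A(I^*)^2=\sum_{I\subset I^*}\mathbb P(I|I^*)\,\|F_I\|_J^2 .$$
We have $F_{I^+}=\sum_{I\subset I^+}\mathbb P(I|I^+)e^{i\phi_I}F_I$, where $\phi_I=\Phi(X_I,\cdot)-\Phi(X_{I^+},\cdot)$. On a cylinder lying $d$ letters below $J'$,
$$\operatorname{osc}(e^{i\phi_I}F_I)\le(\varepsilon_2+\varepsilon_1\theta^{r'})\,\theta^d\|F_I\|_J\le\tfrac12\varepsilon_1\theta^d\|F_I\|_J .$$
Also $|F_{I^+}|\le\sum_{I^*\subset I^+}\mathbb P(I^*|I^+)|F_{I^*}|$. Therefore
$$Q(J')\le\sum_{I^*}\mathbb P(I^*)\max\Big(\tfrac12A(I^*),\ \sup_{J'}|F_{I^*}|\Big)^2 .$$
Always $|F_{I^*}|\le A(I^*)$ on $J$. So (2.2) follows if, for each $I^*$, some $J'$ satisfies $\sup_{J'}|F_{I^*}|^2\le(1-\varepsilon_3)A(I^*)^2$.

Suppose this fails for $I^*$, and normalize $A(I^*)=1$. Apply property 3 to $(I^*,J)$, noting that $1/C_1<s(I^*,J)\le1$. Since $\varepsilon_2\le C_1^{-r-1}$, we may shrink $I_1,I_2$ to members of $\mathcal I_{\varepsilon_2}(J)$. Their conditional probabilities in $I^*$ are at least some $p_0=p_0(\varepsilon_2)>0$. By assumption there are $Y_i\in J_i$ with $|F_{I^*}(Y_i)|^2>1-\varepsilon_3$.

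Write $F_{I^*}=\sum_I\mathbb P(I|I^*)w_I$, where $w_I=e^{i(\Phi(X_I,\cdot)-\Phi(X_{I^*},\cdot))}F_I$. At $Y_1$ and at $Y_2$,
$$\sum_I\mathbb P(I|I^*)\Big(|w_I-F_{I^*}|^2+\|F_I\|_J^2-|w_I|^2\Big)=1-|F_{I^*}|^2<\varepsilon_3 .$$
Put $\varepsilon'=(\varepsilon_3/p_0)^{1/2}$. For $I=I_1,I_2$ we obtain $w_I(Y_i)=F_{I^*}(Y_i)+O(\varepsilon')$ and $\|F_I\|_J\le2$. In particular $|F_I(Y_1)-F_I(Y_2)|\le2\varepsilon_1$. The product
$$w_{I_1}(Y_1)\,\overline{w_{I_2}(Y_1)}\;\overline{w_{I_1}(Y_2)}\,w_{I_2}(Y_2)$$
thus equals both $1+O(\varepsilon')$ and $e^{i\square\Phi}+O(\varepsilon_1+\varepsilon')$. Since $C_1^{-2}\le|\square\Phi|\le1$, this is impossible for small $\varepsilon_1$ and $\varepsilon_3$. ∎

## §3. Application to the Anderson–Bernoulli model

Let $D$ be the adjacency matrix of the path $\{1,\dots,W\}$. The transfer matrices are
$$g(\omega)=\begin{pmatrix}E-D-\lambda\operatorname{diag}\omega&-1\\1&0\end{pmatrix},\qquad\omega\in\{1,-1\}^W .$$
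They preserve the form $\langle(a,b),(a',b')\rangle=a\cdot b'-b\cdot a'$. Let $A$ be their common value at $\lambda=0$, and put $\mathbf e_i=(0,e_i)$. Then
$$g(\omega)=A\prod_{i=1}^W\tau_{\mathbf e_i}(-\lambda\omega_i).\tag{3.1}$$
A *word* $B$ of length $|B|$ is a product of $|B|$ such matrices, its *letters*. Random words are uniformly distributed.

**Theorem 1.** *There is $c=c(W)>0$ such that the following holds for all $E\in\mathbb R$ and $0<|\lambda|\le1/4$. There is a neighbourhood $\mathcal O$ of $1$ in $G$ such that every unit vector $f$, in every unitary representation $\pi$ of $G$, satisfies*
$$\big\|\mathbb E_{|B|=3}\,\pi(B^{-1})f\big\|\le1-c\qquad\text{or}\qquad\sup_{g\in\mathcal O}d_f(g)\le\tfrac12 .$$
*For fixed $\lambda$, the set $\mathcal O$ can be chosen locally independent of $E$.*

*Proof.* Let $t=2\lambda$, $g_0=g(1,\dots,1)$ and $v_{n,i}=g_0^{-n}\mathbf e_i$ for $n=0,1,2$. By (3.1), changing one sign in the word $g_0^3$ produces $g_0^3\tau_{v_{n,i}}(t)$. A direct computation gives
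$$\langle v_{n,i},v_{n,j}\rangle=0,\qquad\langle v_{n,i},v_{n+1,j}\rangle=-\delta_{ij},\qquad\langle v_{0,i},v_{2,j}\rangle=(D+\lambda-E)_{ij}.$$
Hence $v_{1,1},v_{0,1},v_{2,2},v_{1,2}$ is a chain, whatever the values of $E$ and $\lambda$.

The group $\Gamma$ generated by the $\tau_{v_{n,i}}(t)$ is Zariski dense in $G$. Indeed, the Lie algebra of its Zariski closure contains each $v_{n,i}^2$. These vectors span $\mathbb R^{2W}$, and the graph joining non-orthogonal pairs among them is connected. If $\langle u,w\rangle\ne0$, then $[w^2,u^2]$ is a nonzero multiple of $uw$. If $\langle u,w\rangle=0\ne\langle v,w\rangle$, the same is true of $[w^2,uv]$. By induction on the distance in the graph, the Lie algebra contains all products $uw$.

The adjoint representation is irreducible. So the elements $(g\rho)^2$ span $\mathfrak{sp}(2W)$ as $g$ runs over products of at most $\dim G$ generators of $\Gamma$ and their inverses. By the inverse function theorem, every element near $1$ is a product of $\dim G$ elements $g\tau_\rho(s)g^{-1}$ with $s$ small, locally uniformly in $E$. Lemma 3 then gives, for every unit vector $f_0$,
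$$d_{f_0}(g)\le C_W\max_{n,i}d_{f_0}(\tau_{v_{n,i}}(t))+\tfrac14\tag{3.2}$$
for $g$ in a neighbourhood of $1$ that does not depend on $\pi$ or $f_0$.

Take $f_0=\pi(g_0^{-3})f$. For independent words $B,B'$ of length 3,
$$1-\|\mathbb E\,\pi(B^{-1})f\|^2=\tfrac12\mathbb E\|\pi(B^{-1})f-\pi(B'^{-1})f\|^2 .$$
If the first alternative of the theorem fails, the maximum in (3.2) is therefore at most $2^{3W+1}\sqrt c$. For small $c$, the second alternative follows from (3.2) after conjugating by $g_0^3$. ∎

Apply this to the unitary representation on $L^2$ of the Lagrangian Grassmannian. Averaging $\pi$ against a smooth probability density on $\mathcal O$ gives a smoothing operator, so the second alternative implies $\|f\|_2\le C\|f\|_{H^{-1}}$. Thus for all $f$,
$$\big\|\mathbb E_{|B|=3}\,\pi(B^{-1})f\big\|_2\le(1-c)\|f\|_2+C(E,\lambda)\|f\|_{H^{-1}} .\tag{3.3}$$
Iterating (3.3) gives the strip analogue of [B1, (5.6)], with a number of steps depending only on $W$.

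We turn to closed channels. Fix $E_*$ in the spectrum of $\Delta$, and let $(E,\lambda)$, $\lambda\ne0$, range over a small neighbourhood of $(E_*,0)$.

The eigenvalues of $D$ are $E_l=2\cos\frac{\pi l}{W+1}$, and its eigenvectors $\varphi_l$ satisfy $\varphi_l(1)\neq0$. The $l$-th *channel* is the plane spanned by $(\varphi_l,0)$ and $(0,\varphi_l)$. On it, $A$ has eigenvalues $\zeta_l^{\pm1}$ with $\zeta_l+\zeta_l^{-1}=E-E_l$. Call the channel *closed* if $|E_*-E_l|>2$, and in that case take $|\zeta_l|>1$. Since $|E_l-E_{l'}|<4$, the numbers $E_*-E_l$ have the same sign for all closed channels. Hence **their moduli $|\zeta_l|$ are distinct**.

Write $\mathbb R^{2W}=\mathsf U\oplus\mathsf C\oplus\mathsf S$. Here $\mathsf U$ and $\mathsf S$ are spanned by the expanding and contracting eigenvectors of the closed channels, and $\mathsf C\ne0$ is the sum of the other channels. After a symplectic conjugation analytic in $E$, this splitting is independent of $E$.

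At $E_*$ the spectrum of $A_{\mathsf C}$ lies on the unit circle. So if $\mathsf U\neq 0$, we can fix norms and $\theta<1$ with $\|A_{\mathsf U}^{-1}\|\,\|A_{\mathsf C}^{\pm1}\|<\theta$.

Let $G_-$ and $G_+$ be the block lower and upper unitriangular subgroups of $G$. An element $g\in G$ with invertible $\mathsf U\to\mathsf U$ block factors uniquely as
$$g=n_-(g)\,m(g)\,n_+(g),\qquad n_\pm(g)\in G_\pm,\qquad m(g)=\operatorname{diag}\big(h(g),\gamma(g),(h(g)^\dagger)^{-1}\big).$$
Here $\dagger$ is the symplectic adjoint and $\gamma(g)\in Sp(\mathsf C)$. For any matrix, let $\mathbf x(\cdot)$ be its $\mathsf U\to\mathsf C$ block and $\mathbf y(\cdot)$ its $\mathsf C\to\mathsf U$ block. The maps $\mathbf x$ on $G_-$ and $\mathbf y$ on $G_+$ turn products into sums.

Let $\mathcal B\subset G_-$ be the unit ball, in exponential coordinates, of a Euclidean norm for which conjugation by $A$ is a strict contraction. When $\mathsf U=0$, the set $\mathcal B$ is a point and $\gamma(g)=g$.

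**Lemma 5.** *Every word $B$ has such a factorization, and for each letter $g$,*
$$n_\pm(B)=1+O(\lambda),\qquad m(gB)=(A+O(\lambda))\,m(B),\qquad m(Bg)=m(B)(A+O(\lambda)).\tag{3.4}$$
*For words $Y,Z,X$, put*
$$x(Z,X)=\mathbf x\big(n_-(n_+(Z)n_-(X))\big),\qquad y(Y,Z)=\mathbf y\big(n_+(n_+(Y)n_-(Z))\big),$$
$$F=x(Z,X)\,h(Z)^{-1}\,y(Y,Z)\,\gamma(Z),\qquad\vartheta=\|h(Z)^{-1}\|\,\|\gamma(Z)\|\le\theta^{|Z|}.$$
*Then*
$$\gamma(YZX)=\gamma(YZ)\,\kappa\,\gamma(Z)^{-1}\gamma(ZX),\qquad\kappa=1+F^\dagger-F+O(\vartheta^2).\tag{3.5}$$
*Formula (3.5) also holds with $Xn$, $n\in\mathcal B$, in place of $X$.*

*Proof.* We have $n_-(gB)=n_-(g\,n_-(B))$ and $m(gB)=m(g\,n_-(B))\,m(B)$. On $\mathcal B$, the map $n\mapsto n_-(gn)$ is an $O(\lambda)$ perturbation of the contraction $n\mapsto AnA^{-1}$. So it preserves $\mathcal B$, and also a ball of radius $O(\lambda)$. Induction, together with the symmetric argument on the right, gives (3.4).

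Put $p=n_+(n_+(Y)n_-(Z))$, $q=n_-(n_+(Z)n_-(X))$ and $p'=m(Z)^{-1}p\,m(Z)$. Multiplying out the factorizations gives
$$m(YZX)=m(YZ)\,m(p'q)\,m(Z)^{-1}m(ZX).$$
Thus $\kappa=\gamma(p'q)$. Let $x=\mathbf x(q)$ and $y'=\mathbf y(p')=h(Z)^{-1}y(Y,Z)\gamma(Z)$.

The blocks $\mathsf C\to\mathsf S$ of $q$ and $\mathsf S\to\mathsf C$ of $p'$ are $-x^\dagger$ and $-y'^\dagger$. The block $\mathsf S\to\mathsf U$ of $p'$ is $O(\vartheta^2)$. Computing $\kappa$ as a Schur complement, we find $\kappa=1+y'^\dagger x^\dagger-xy'+O(\vartheta^2)$, which is (3.5). ∎

By (3.4), for every $\varepsilon>0$ there is a neighbourhood of $(E_*,0)$ in which
$$\|\gamma(B)^{\pm1}\|\le C_\varepsilon e^{\varepsilon|B|}.\tag{3.6}$$

**Lemma 6.** *Assume $\mathsf U\ne0$. Let $Z,z,z'$ be words and $0\neq\Xi\in\operatorname{End}\mathsf C$. The function*
$$\Phi(X,Y)=\operatorname{tr}\big(\Xi\;x(Z,Xz)\,h(Z)^{-1}\,y(z'Y,Z)\big)$$
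*has properties 1–3 of §2, with $s_0\asymp\lambda^2\|\Xi\|\,\|h(Z)^{-1}\|$. All constants depend only on $W$ and $E_*$. The letters of $X$ and $Y$ are read starting from those adjacent to $Z$.*

*Proof.* The factorization of $ZX$ gives
$$\mathbf x(n_-(ZX))=\mathbf x(n_-(Z))+\gamma(Z)\,x(Z,X)\,h(Z)^{-1}.$$
Apply this to the two ways of splitting $ZwX$, and argue in the same way for $y$. We get the exact identities
$$\begin{aligned}x(Z,wX)&=x(Z,w)+\gamma_w\,x(Zw,X)\,h_w^{-1},\\ y(Yw',Z)&=y(w',Z)+h_{w'}^{-1}\,y(Y,w'Z)\,\gamma_{w'} .\end{aligned}\tag{3.7}$$
Here $h_w,\gamma_w$ are the blocks of $m(Z)^{-1}m(Zw)$, and $h_{w'},\gamma_{w'}$ those of $m(w'Z)m(Z)^{-1}$.

On the cylinders $I,J$ defined by $w,w'$, it follows that
$$\square\Phi=\operatorname{tr}\big(\Xi_{IJ}\,\delta x\;\Theta_{IJ}\,\delta y\big),\qquad\Xi_{IJ}=\gamma_{w'}\Xi\gamma_w,\qquad\Theta_{IJ}=h_w^{-1}h(Z)^{-1}h_{w'}^{-1}.\tag{3.8}$$
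In this formula $\delta x$ is a difference of two values of $x(Zw,\cdot)$, and $\delta y$ a difference of two values of $y(\cdot,w'Z)$. Both are $O(\lambda)$. By (3.4), properties 1 and 2 hold with $s(I,J)=C\lambda^2\|\Xi_{IJ}\|\,\|\Theta_{IJ}\|$.

For property 3, let $D_{j,i}=\langle A^j\mathbf e_i,\cdot\rangle A^j\mathbf e_i$. Let $\omega_1,\omega_2,\dots$ be the letters of $X$, respectively $Y$. For any word $Z'$, (3.1) and (3.7) give
$$\begin{aligned}x(Z',X)&=-\lambda\sum_{j\le r}\sum_i\omega_{j,i}\,\mathbf x(D_{j,i})+O_r(\lambda^2)+O(\lambda\theta^r),\\ y(Y,Z')&=-\lambda\sum_{j\le r}\sum_i\omega_{j,i}\,\mathbf y(D_{1-j,i})+O_r(\lambda^2)+O(\lambda\theta^r).\end{aligned}\tag{3.9}$$

We claim that at $E=E_*$ the $\mathbf x(D_{j,i})$, $j\ge1$, span $\operatorname{Hom}(\mathsf U,\mathsf C)$. A linear functional on this space has the form $\delta x\mapsto\sum_l\langle\psi_l,\delta x\,u_l\rangle$, where $\psi_l\in\mathsf C$ and the $u_l$ are the eigenvectors spanning $\mathsf U$. If it annihilates all the $\mathbf x(D_{j,1})$, then
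$$\sum_l\zeta_l^{-j}\,\langle\mathbf e_1,u_l\rangle\,\langle\mathbf e_1,A^{-j}\psi_l\rangle=0\qquad(j\ge1).$$
The last factor is an exponential polynomial in $j$ with unimodular bases. The $|\zeta_l|$ are distinct and $\langle\mathbf e_1,u_l\rangle\ne0$. Hence $\langle\mathbf e_1,A^{-j}\psi_l\rangle=0$ for every $l$ and every $j\in\mathbb Z$.

This says that the solution of $\Delta\psi=E_*\psi$ with data $\psi_l$ vanishes on the boundary row $\mathbb Z\times\{1\}$. By the equation it vanishes on every row, so $\psi_l=0$ and the claim follows. The same argument, with the eigenvectors spanning $\mathsf S$, shows that the $\mathbf y(D_{1-j,i})$ span $\operatorname{Hom}(\mathsf C,\mathsf U)$. In both cases a finite range $j\le r_0$ suffices, uniformly for $E$ near $E_*$.

The bilinear form (3.8) in $(\delta x,\delta y)$ has norm comparable to $\|\Xi_{IJ}\|\,\|\Theta_{IJ}\|$, as one sees by testing on operators of rank one. It therefore has this size on some pair $\big(\mathbf x(D_{j,i}),\mathbf y(D_{1-j',i'})\big)$ with $j,j'\le r_0$. Let $I_1,I_2$ differ only in the sign $\omega_{j,i}$, and $J_1,J_2$ only in $\omega_{j',i'}$. Property 3 now follows from (3.9), on taking $r$ large and then $\lambda$ small. ∎

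## §4. Smoothing and the Furstenberg measure

Let $\Lambda$ be the Lagrangian Grassmannian of $\mathsf C$, with a Riemannian metric, and let $d=\dim\Lambda$. The *frequencies* of a function on $\Lambda$ are the square roots of the Laplace eigenvalues in its expansion.

Let $N$ be a large parameter. All words below have length $O(\log N)$. We write $a\preceq b$ if $a\le CN^\delta b$, where $\delta>0$ can be made as small as we wish by shrinking the neighbourhood of $(E_*,0)$. The choice of $\delta$ comes after that of the Sobolev indices and of the constants in $O(\log N)$. The constant $C$, and the meaning of "$N$ large", may depend on all of these and on $\lambda$, but are locally uniform in $E$.

By (3.6), composition with $\gamma(B)^{\pm1}$ has norm $\preceq1$ on $C^s(\Lambda)$ and on $H^{\pm s}(\Lambda)$, for each fixed $s$.

Let $\ell=3\lceil C_0\log N\rceil$. For fixed words $z,z'$ and a random word $w$ of length $\ell$, put
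$$\beta=\gamma(z'wz)\,\gamma(z)^{-1},\qquad\mathcal Tf=\mathbb E_w\,f\circ\beta .\tag{4.1}$$

**Lemma 7.** *There are $c_1,C_0>0$, depending only on $W$ and $E_*$, such that for $N^{1/4}\le M\le N^3$,*
$$\|\mathcal Tf\|_2\preceq M^{-c_1}\big(\|f\|_2+M^{-1}\|f\|_{H^1}+M\|f\|_{H^{-1}}\big).\tag{4.2}$$

*Proof. Case $\mathsf U=0$.* At $E_*$, the matrix $A$ is a direct sum of $2\times2$ blocks with traces in $[-2,2]$. Each block has conjugates arbitrarily close to $SO(2)$. We may therefore choose the metric on $\Lambda$ so that, near $(E_*,0)$, the Jacobians of all letters are as close to 1 as we like. Then (3.3) gives
$$\|\mathbb E_{|B|=3}\,f\circ B\|_2\le(1-c/2)\|f\|_2+C\|f\|_{H^{-1}} .$$
Here $\beta=z'w$. Iterating $\ell/3$ times, with $C_0\geq1$, we get $\|\mathcal Tf\|_2\preceq N^{-c/2}\|f\|_2+\|f\|_{H^{-1}}$. This implies (4.2).

*Case $\mathsf U\ne0$.* Write $w=YZX$, where $|X|=\ell/3$ and $Z$ is the shortest word next to $X$ with $\|h(Z)^{-1}\|\le M^{-3/4}$. By (3.4), $\|h(Z)^{-1}\|\asymp M^{-3/4}$, and $|Z|\le\ell/3$ if $C_0$ is large. Condition on $Z$. Then $X$ and $Y$ are independent uniform words of length at least $\ell/3$.

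By (3.5), applied to $z'Y,Z,Xz$, we have $\beta=\beta_Y\kappa\beta_X$, where $\beta_X$ depends only on $X$ and $\beta_Y$ only on $Y$. Put $f_Y=f\circ\beta_Y$. It suffices to bound
$$\big(\mathbb E_X\|\mathbb E_Y\,f_Y\circ\kappa\|_2^2\big)^{1/2}\tag{4.3}$$
by the right side of (4.2). Recall that $\kappa=1+\mathcal Z+O(\vartheta^2)$, where $\mathcal Z=F^\dagger-F\in\mathfrak{sp}(\mathsf C)$ is $O(\vartheta)$ and $\vartheta\preceq M^{-3/4}$.

Take a partition of unity $\chi_\alpha$ with $|\nabla\chi_\alpha|\lesssim M^{1/2}$, supported on coordinate balls of radius $M^{-1/2}$ centred at points $L_\alpha$. Choose the balls so that their doubles have bounded overlap. Put $f_{\alpha,Y}=\chi_\alpha f_Y$.

On the doubled ball, $\kappa$ is $C^1$-close to the identity. It differs from translation by the constant vector $\mathcal Z(L_\alpha)$ by $O(\vartheta M^{-1/2}+\vartheta^2)\preceq M^{-5/4}$. Replacing $\kappa$ by this translation in each $f_{\alpha,Y}\circ\kappa$ therefore costs
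$$\preceq M^{-5/4}\big(\|f\|_{H^1}+M^{1/2}\|f\|_2\big).$$
By bounded overlap and Plancherel's theorem, it remains to estimate
$$\sum_\alpha\int\mathbb E_X\big|\mathbb E_Y\,e^{i\xi\cdot\mathcal Z(L_\alpha)}\hat f_{\alpha,Y}(\xi)\big|^2d\xi .\tag{4.4}$$
We distinguish three ranges of $\xi$.

(i) $M^{7/8}\le|\xi|\le M^{9/8}$. The group $Sp(\mathsf C)$ acts transitively on the compact manifold $\Lambda$. So $\xi\cdot\mathcal Z(L_\alpha)=\operatorname{tr}(\Xi_0\mathcal Z)$ for some $\Xi_0\in\mathfrak{sp}(\mathsf C)$ with $\|\Xi_0\|\asymp|\xi|$. Since $\Xi_0^\dagger=-\Xi_0$, this is the phase of Lemma 6 with $\Xi=-2\gamma(Z)\Xi_0$. For $N$ large, $M^{1/10}\le s_0\le M^{1/2}$. Lemma 4, with the roles of $X$ and $Y$ exchanged, bounds this part of (4.4) by $\preceq M^{-c/10}\|f\|_2^2$.

(ii) $|\xi|>M^{9/8}$. This part is $\preceq M^{-9/4}\big(\|f\|_{H^1}^2+M\|f\|_2^2\big)$.

(iii) $|\xi|<M^{7/8}$. Write $f_Y=u-\operatorname{div}\nabla u$, with $\|u\|_{H^1}=\|f_Y\|_{H^{-1}}$. In coordinates, $f_{\alpha,Y}=u_0+\sum_j\partial_ju_j$. The $L^2$ norms of $M^{-1/2}u_0$ and of the $u_j$ are bounded by a constant times the $H^1$ norm of $u$ on the ball. So this part is $\preceq M^{7/4}\|f\|_{H^{-1}}^2$.

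Together these estimates prove (4.2). ∎

**Lemma 8.** *For every $Q>0$ there is $R\in\mathbb Z_+$, depending only on $Q,W,E_*$, with the following property in a small enough neighbourhood of $(E_*,0)$. Let $\mathcal T_1,\dots,\mathcal T_R$ be operators of the form (4.1). If $f$ has frequencies in $[M,2M]$, where $N^{1/4}\le M\le N^3$ and $N$ is large, then*
$$\|\mathcal T_1\cdots\mathcal T_Rf\|_\infty\le N^{-Q}\|f\|_2 .$$

*Proof.* Let $\|f\|_2=1$, $Q'=2Q+6d+2$ and $R=\lceil8Q'/c_1\rceil$. Let $f_j$ be the result of applying the $j$ rightmost operators to $f$. For each fixed $s$, we have $\|f_j\|_{H^{\pm s}}\preceq M^{\pm s}$.

Take $s\ge16Q'/c_1$. As long as $\|f_j\|_2\ge N^{-Q'}$, interpolation gives
$$\|f_j\|_{H^{\pm1}}\le\|f_j\|_2^{1-1/s}\,\|f_j\|_{H^{\pm s}}^{1/s}\preceq M^{\pm1}N^{c_1/16}\|f_j\|_2 .$$
Lemma 7 then yields $\|f_{j+1}\|_2\le N^{-c_1/8}\|f_j\|_2$. Hence $\|f_j\|_2\le N^{-Q'}$ for some $j\le R$, and so $\|f_R\|_2\preceq N^{-Q'}$. Finally,
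$$\|f_R\|_\infty\lesssim\|f_R\|_{H^d}\le\|f_R\|_2^{1/2}\|f_R\|_{H^{2d}}^{1/2}\preceq N^{3d-Q'/2}=N^{-Q-1}.\qquad∎$$

Let $\nu_E$ be the Furstenberg measure, that is, the stationary probability measure on the Lagrangian Grassmannian of $\mathbb R^{2W}$. Its uniqueness is recalled in §5.

Suppose $\mathsf U=0$, and take the words $z,z'$ empty. Stationarity gives $\nu_E(f)=\nu_E(\mathcal T^Rf)$. By Lemma 8 with $N=M$, the part of $\nu_E$ with frequencies in $[M,2M]$ has $L^2$ norm at most $M^{-Q}$ for large $M$. The set of $E_*$ with no closed channel is a compact interval. We have proved

**Theorem 2.** *For every $k$ there is $\lambda_0(k,W)>0$ such that $\nu_E$ has a $C^k$ density whenever $0<|\lambda|<\lambda_0$ and $|E|\le2-2\cos\frac\pi{W+1}$.*

## §5. Density of states

We return to a general $E_*$. Words act on $\mathcal Y=\mathcal B\times\Lambda$ by
$$B\cdot(n,L)=\big(n_-(Bn),\ \gamma(Bn)L\big).$$
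The map $(n,L)\mapsto n(\mathsf U\oplus L)$ intertwines this action with the action on Lagrangian subspaces of $\mathbb R^{2W}$. Let $T=T_E$ be the Markov operator $Tu=\mathbb E_\omega\,u\circ g(\omega)$ on $\mathcal Y$.

We have
$$n_-(Bn)=n_-(B)\cdot m(B)\,n_-(n_+(B)n)\,m(B)^{-1},\qquad\gamma(Bn)=\gamma(B)\,\gamma(n_+(B)n).\tag{5.1}$$
In exponential coordinates, conjugation by $m(B)$ on $G_-$ has norm $O(\theta^{|B|})$. Together with (3.6), this gives
$$\|T^ju\|_{C^p}\preceq\|u\|_{C^p}\qquad\text{for } j=O(\log N).\tag{5.2}$$

**Lemma 9.** *Let $p\ge8d$ and $s<p/2$ be non-negative integers. For $(E,\lambda)$ close enough to $(E_*,0)$, $\lambda\ne0$,*
$$\sup_{j\ge0}\|T^ju\|_{C^s}\le C\|u\|_{C^p},$$
*where $C$ depends on $\lambda$ but is locally uniform in $E$.*

*Proof.* Put
$$K(u,N)=\inf_v\big(\|u-v\|_\infty+N^{-p}\|v\|_{C^p}\big).$$
Take $R$ from Lemma 8 with $Q=p$. Choose $\ell'=O(\log N)$ with $\theta^{\ell'}\le N^{-p-3}$ (take $\ell'=0$ if $\mathsf U=0$), and let $j_N=R\ell+(R+1)\ell'$. We claim that for $N$ large,
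$$\|v\|_\infty\le1,\quad\|v\|_{C^p}\le N^{2p}\qquad\Longrightarrow\qquad K(T^{j_N}v,N)\le N^{-p/2}.\tag{5.3}$$

Write a random word of length $j_N$ as $B=z_Rw_Rz_{R-1}\cdots w_1z_0$, with $|w_i|=\ell$ and $|z_i|=\ell'$. Put $\beta_i=\gamma(z_iw_iz_{i-1})\gamma(z_{i-1})^{-1}$. Apply (5.1) to $z_R$, and (3.5) successively with $Z=z_{R-1},\dots,z_0$. This shows that $B\cdot(n,L)$ lies within distance $\preceq N^{-p-3}$ of
$$\big(n_-(z_R),\ \beta_R\cdots\beta_1\gamma(z_0n)L\big).$$
Given the $z_i$, the $\beta_i$ are independent and of the form (4.1). By interpolation, $\|v\|_{C^1}\lesssim N^2$. Hence
$$T^{j_N}v(n,L)=\mathbb E_{z}\,(\mathcal T_1\cdots\mathcal T_Rv_z)\big(\gamma(z_0n)L\big)+O(N^{-p}),\qquad v_z=v(n_-(z_R),\cdot).\tag{5.4}$$

Split $v_z$ according to frequency.

- The part above $N^3$ has sup norm $\lesssim N^{-3(p-d)}N^{2p}=N^{3d-p}$. The $\mathcal T_i$ do not increase sup norms.
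- The part between $N^{1/4}$ and $N^3$ consists of $O(\log N)$ dyadic pieces. By Lemma 8, each contributes $O(N^{-p})$ to (5.4).
- The part below $N^{1/4}$ has $C^p$ norm $\lesssim N^{(p+d)/4}$. Its contribution to (5.4) has $C^p(\mathcal Y)$ norm $\preceq N^{(p+d)/4}$.

Since $p\ge8d$, this proves (5.3).

For a general $u$, choose $v$ achieving $K(u,N^2)$ up to a factor 2. As $K(u,N^2)\le\|u\|_\infty$, we have $\|v\|_\infty\le3\|u\|_\infty$ and $\|v\|_{C^p}\le2N^{2p}\|u\|_\infty$. So (5.3) gives
$$K(T^{j_N}u,N)\le2K(u,N^2)+3N^{-p/2}\|u\|_\infty\qquad(N\ge N_0).\tag{5.5}$$

Now let $\|u\|_{C^p}\le1$ and $a_j=\sup_{N\ge1}N^{p/2}K(T^ju,N)$, which is finite. We bound $N^{p/2}K(T^ju,N)$ in three cases.

- If $N<N_0$, it is at most $N_0^{p/2}$.
- If $N\ge N_0$ and $j<j_N$, it is bounded by a constant, by (5.2).
- Otherwise it is at most $2N^{-p/2}a_{j-j_N}+3$, by (5.5).

Thus $a_j\le C+\frac12\max_{i<j}a_i$, and the $a_j$ are bounded.

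Consequently there are functions $v_N$ with $\|T^ju-v_N\|_\infty\lesssim N^{-p/2}$ and $\|v_N\|_{C^p}\lesssim N^{p/2}$. By interpolation, $\|v_{2N}-v_N\|_{C^s}\lesssim N^{s-p/2}$. Summing over dyadic $N$ proves the lemma. ∎

The last step follows the scheme of [B2, §3]. Let $\mathcal L(E)$ be the sum of the $W$ largest Lyapunov exponents. We use two classical facts.

(a) The letters generate a Zariski dense subgroup of $G$, by the proof of Theorem 1. So the action on the span of the Lagrangian $W$-vectors is strongly irreducible and proximal [G-M]. By the theorems of Furstenberg and Le Page (see [B-L]), the stationary measure $\nu_E$ is unique, and
$$\mathcal L(E)=\nu_E(\phi_E),\qquad\phi_E(L)=\mathbb E_\omega\log\frac{\|(\wedge^Wg(\omega))\,\xi_L\|}{\|\xi_L\|},$$
where $\xi_L$ is a $W$-vector representing $L$. Moreover, for some $\alpha>0$ and some $j$,
$$\sup_{L\ne L'}\ \mathbb E_{|B|=j}\Big(\frac{\operatorname{dist}(BL,BL')}{\operatorname{dist}(L,L')}\Big)^\alpha<1 .$$
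This inequality persists under small changes of $E$.

(b) The Thouless formula for the strip [C-S] states that
$$\mathcal L(E)=W\int\log|E-E'|\,d\mathcal N(E').$$

Pull $\phi_E$ back to $\mathcal Y$, fix $y_0\in\mathcal Y$, and put $\mathcal L_j(E)=T_E^j\phi_E(y_0)$. By (a), locally uniformly in $E$,
$$|\mathcal L_j(E)-\mathcal L(E)|\le Ce^{-c(\lambda)j}.\tag{5.6}$$

By the Leibniz rule, a derivative of $\mathcal L_j$ of order at most $k+2$ is a sum of $O(j^{k+2})$ terms of the form
$$T^{j_0}(\partial_E^{i_1}T)\,T^{j_1}\cdots(\partial_E^{i_r}T)\,T^{j_r}\,\partial_E^{i_0}\phi_E\,(y_0),\qquad r\le i_0+\dots+i_r\le k+2 .$$
The operator $\partial_E^iT$ maps $C^{s+i}$ to $C^s$, and $\phi_E$ is smooth in all variables. Lemma 9, used for finitely many values of $p$ depending only on $k$ and $d$, bounds each term independently of $j$. Thus $\|\mathcal L_j\|_{C^{k+2}}\le Cj^{k+2}$ on small intervals.

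Interpolating this bound with (5.6) shows that $\sum_j\|\mathcal L_{j+1}-\mathcal L_j\|_{C^{k+1}}$ converges. So $\mathcal L$ is $C^{k+1}$ on a neighbourhood of $E_*$ that does not depend on $\lambda$, for all small $\lambda\ne0$.

Finitely many such neighbourhoods cover the spectrum of $\Delta$, and hence that of $H$ when $\lambda$ is small. Off the spectrum, $\mathcal L$ is analytic by (b), and its derivatives decay like $1/|E|$ or faster. Therefore $\mathcal L'\in H^k(\mathbb R)$.

By (b), $\mathcal L'$ is a constant multiple of the Hilbert transform of $d\mathcal N$. So $d\mathcal N$ has a density in $H^k(\mathbb R)\subset C^{k-1}(\mathbb R)$. We have proved

**Theorem 3.** *Let $W\ge2$ and $k\ge1$. There is $\lambda_0(k,W)>0$ such that for every real $\lambda$ with $0<|\lambda|<\lambda_0$, the IDS of the Anderson–Bernoulli model on $\mathbb Z\times\{1,\dots,W\}$ is of class $C^k$ on $\mathbb R$. In particular, for all sufficiently small $\lambda\ne0$ the density of states is a bounded continuous function.*

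## §6. Further comments

Neither mechanism is available for $W=1$. Inside the band there is no closed channel. Moreover, for transcendental $\lambda$ the two shears produced by sign changes at neighbouring sites generate a free group, so there is no counterpart of Lemma 2. Our method therefore does not decide whether the IDS of the chain is $C^k$ for every $k$ and all $0<|\lambda|<\lambda_0(k)$.

The threshold $\lambda_0$ depends on $W$, and we draw no conclusion for $\mathbb Z^2$. For fixed $\lambda$ we obtain only a finite order of smoothness. The $C^k$ norms cannot stay bounded as $\lambda\to0$, since the free IDS is not Lipschitz.

The proof of Theorem 1 uses only that the cross-section is connected and contains an edge. That theorem therefore holds on $\mathbb Z\times\mathcal G$ for every finite connected graph $\mathcal G$ with at least two vertices. Extending Theorem 3 to these graphs at all energies would require a substitute for the spanning argument in Lemma 6.
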